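\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}
\newenvironment{remarks}{\begin{trivlist}\item {\bf Remarks.\,}}{\mbox{}\hfill$\square$\end{trivlist}}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\VV{{\mathbb V}}
\def\OO{{\mathcal O}}
\def\KK{{\mathcal K}}
\def\YY{{\mathcal Y}}
\def\poly{{\mathcal P}}
\def\Gr{{\bf Gr}}
\def\gp{{\mathsf G}}
\def\tor{{\mathsf T}}
\def\un{{\mathsf N}}
\def\bor{{\mathsf B}}
\def\palg{{\CC[\un]}}
\def\fg{{\mathfrak g}}
\def\fn{{\mathfrak n}}
\def\ft{{\mathfrak t}}
\def\pp{{\bf p}}
\def\qq{{\bf q}}
\def\nn{{\bf n}}
\def\la{\langle}
\def\ra{\rangle}
\def\wM{\widetilde M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\Ad}{Ad}
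\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Hamiltonian flows and Mirkovi\'c-Vilonen cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Let $M$ be a Mirkovi\'c-Vilonen cycle for a simply laced group, and let $\poly_M\in\palg$ be its MV-polynomial. Anderson and Kogan conjectured, in type~A, that if $\poly_M$ is a cluster monomial, then its lowest term on the loops representing points of $M$ is a certain Jacobian. We prove this, and show that the identity holds exactly when $M$ is real, that is, when the convolution $M*M$ is again an MV-cycle. The explanation comes from Poisson geometry. Up to scalars, the real MV-polynomials are precisely the homogeneous polynomials whose logarithm generates a Hamiltonian $\CC^*$-action, and the orbits of this action are the loops of $M$. For the proof we construct the standard Poisson bracket on the algebra of all MV-cycles. The bracket and the characterization of real MV-polynomials extend to all types.

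\vspace{3mm}
\noindent (Mathematics subject classification numbers: 14M15, 17B63, 13F60)
\end{abstract}

\maketitle

\section{Introduction}

The cycles that Mirkovi\'c and Vilonen~\cite{MV} found in the affine Grassmannian span an algebra under convolution. Anderson and Kogan~\cite{AK} identified it, in type~A, with the algebra $\palg$ of functions on a maximal unipotent group, so that each MV-cycle $M$ acquired an MV-polynomial $\poly_M$. We first recall what has been learned since.

Baumann, Kamnitzer and Knutson~\cite{BKK} extended the isomorphism to all types and proved that the MV-polynomials form a biperfect basis. Baumann, Gaussent and Littelmann~\cite{BGL} found many cluster monomials in this basis, and showed that it differs from the dual canonical basis. Bai, Dranowski and Kamnitzer~\cite{BDK} computed the convolutions corresponding to exchange relations in type~$\rm A_3$. Fell, Goertzen, Maltoni, Romanov and Zhang~\cite{FGMRZ} expressed the change to the dual canonical basis in type~A by characteristic cycles.

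In these works one passes from a cycle to its polynomial by repeated intersections or convolutions. Anderson and Kogan asked for a direct link, and found one experimentally. A point of $M$ is represented by a loop $n(t)$ in $\un$, on which $\poly_M$ can be evaluated. Their Conjecture~5.3 says that when $\poly_M$ is a cluster monomial,
\begin{equation}
\label{eq:intro}
\poly_M(n(t))=\chi(n)\,t^{-d}+\text{higher powers of $t$}.
\end{equation}
Here $d$ depends only on the weight of $M$, and $\chi$ is a Jacobian, the ratio of the two extreme Pl\"ucker coordinates on $M$. They saw that (\ref{eq:intro}) can fail for other cycles, and had no explanation for it. In this paper we prove the conjecture, explain it, and determine all the cycles for which it holds.

Following Leclerc's terminology for the dual canonical basis~\cite{Le}, call $M$ {\em real} if $M*M$ is a single MV-cycle with multiplicity one. Call a homogeneous polynomial $f$ {\em periodic} if the Hamiltonian flow of $\log f$ for the standard Poisson structure, suitably normalized, is an algebraic $\CC^*$-action on $\{f\neq0\}$. Our main result (Theorem~\ref{thm:main}) says that in every simply laced type
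\[
M \text{ is real}\iff \poly_M\text{ is periodic}\iff\text{(\ref{eq:intro}) holds on $M$},
\]
and that every periodic polynomial is a multiple of an MV-polynomial. An orbit of a $\CC^*$-action is a loop, and the orbits for $\poly_M$ sweep out $M$. Thus a real MV-cycle and its polynomial determine each other without induction. In particular, the open part $\{\chi\ne0\}$ of a real cycle is smooth and is homotopy equivalent to $\{\poly_M\neq0\}$ (Corollary~\ref{cor:smooth}).

Cluster monomials are easily seen to be periodic. This gives the conjecture (Theorem~\ref{thm:AK}). It also shows that all cluster monomials are MV-polynomials, as predicted in \cite[Conjecture~5.1]{AK}. We do not address the determinantal formulas conjectured there.

The function $\chi$ is what connects the two sides. Convolution is the divisor of the parameter on a Beilinson-Drinfeld family. We show that the Poisson bracket of any two MV-polynomials is given by the divisor of $\chi$ on the same family (Theorem~\ref{thm:poisson}).

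Several ingredients have precedents. The function $\chi$ is the equation of the boundary of the zastava space~\cite{BF}, and our formula for its derivative is of a kind familiar for tau functions~\cite{SW}. Danilenko~\cite{Da} related line bundles on convolution spaces to Casimir operators. The Hamiltonian flows of minors were shown to be complete by Gekhtman and Yakimov~\cite{GeY} and by Lu and Mi~\cite{LuMi}. Our degrees $\deg_fg$, and the use of high powers of a real element, are modelled on the theory of real simple modules of Kang, Kashiwara, Kim and Oh~\cite{KKKO}, although no categorification is needed here.

The paper is arranged as follows. Section~\ref{sec:MV} recalls MV-cycles, their convolution and their polynomials. Section~\ref{sec:bracket} constructs the Poisson bracket on cycles. Section~\ref{sec:periodic} attaches a cycle to each periodic polynomial. Section~\ref{sec:real} proves the main theorem, fixes the constant in type~A, and treats the remaining types. The Appendix contains the little that we need about cluster algebras.

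\section{MV-Cycles}
\label{sec:MV}

Until Section~\ref{sec:other}, $\gp$ is a simply connected, simply laced simple group over $\CC$.

\subsection{Notation}

Fix opposite Borel subgroups $\tor\un$ and $\bor^-=\tor\un^-$. Identify $\ft$ with its dual by the invariant form with $(\alpha,\alpha)=2$ for roots. The symbols $\alpha_i,\varpi_i,\rho,w_0$ have their usual meaning, we fix a lift of $w_0$ to $\gp$, and $|\nu|=(\rho,\nu)$. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$ and put $x_i(a)=\exp(ae_{\alpha_i})$.

A polynomial $f\in\palg$ has {\em weight} $\nu$ if $f(hnh^{-1})=\nu(h)f(n)$ for $h\in\tor$. Let $L_i$ and $R_i$ be the derivatives along left and right multiplication by $x_i(a)$. Only constants are killed by all $L_i$. The anti-automorphism $\sigma$ of $\un$ that fixes every $x_i(a)$ preserves weights and exchanges $L_i$ with $R_i$.

Let $v_i$ be a highest weight vector of the $i$th fundamental representation, and $v_i^*$ the corresponding coordinate. Let $V_i$ be the space of functions $n\mapsto v_i^*(nv)$, and put $p_i(n)=v_i^*(nw_0v_i)$. The space $V_i$ is generated from $p_i$ by the operators $R_j$, and the spaces $V_i$ together generate the algebra $\palg$.

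\subsection{Loop model}
\label{sec:loops}

Let $\OO=\CC[[t]]$, $\KK=\CC((t))$ and $\Gr=\gp(\KK)/\gp(\OO)$. By a {\em loop} we mean an element of $\un(\KK)$. As in~\cite{AK}, let $T_0=\un(\KK)/\un(\OO)\subset\Gr$, and let $S_\nu$ be the $\un^-(\KK)$-orbit of $t^{-\nu}$. A loop $n$ represents a point of $S_\nu$ exactly when, for each $i$, the highest order of a pole of $g(n)$ with $g\in V_i$ is $(\varpi_i,\nu)$. By~\cite{MV}, the intersection $S_\nu\cap T_0$ has pure dimension $|\nu|$, and $\overline{S_\nu}$ is the union of the $S_{\nu'}$ with $\nu'\le\nu$.

An {\em MV-cycle of weight $\nu$} is the closure in $T_0$ of an irreducible component of $S_\nu\cap T_0$. This is the dense subset $M^\circ$ of~\cite{AK}, shifted to have lowest coweight zero. Let $\wM\cong M\times\un(\OO)$ be the set of loops representing points of $M$. For $g\in\palg$, let $\deg_Mg$ be the highest order of a pole of $g(n)$ for $n\in\wM$.

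Throughout, $M$ and $K$ denote MV-cycles of weights $\nu$ and $\kappa$, and
\[
d=\tfrac12(\nu,\nu).
\]

For $\lambda$ dominant and $w$ in the Weyl group, consider the irreducible representation with lowest weight vector $v_{-\lambda}$. The {\em minor} $\Delta_{w,\lambda}(n)$ is the coordinate of $nv_{-\lambda}$ along the extremal vector of weight $-w\lambda$. Since $\wM$ is stable under right multiplication by $\un$, the number $\deg_M\Delta_{w,\lambda}$ is the generic pole order of the whole row of $n$ indexed by $-w\lambda$. These numbers therefore determine the $w\un(\KK)w^{-1}$-orbits through a generic point of $M$, that is, the vertices of its MV-polytope. By Kamnitzer's theorem~\cite{Ka}, {\em they determine $M$}.

\subsection{The function $\chi$}

The Grassmannian $\Gr$ embeds in the projective space of the basic representation $\VV$ of the affine Lie algebra. The point $t^{-\nu}$ goes to an extremal vector $u_\nu$ of $\tor$-weight $\nu$, and $\un(\KK)$ and $\un^-(\KK)$ act on $\VV$. Let $\chi_\nu(n)$ be the coefficient of $u_\nu$ in $nu_0$. If $n$ represents the point $n^-t^{-\nu}$ of $S_\nu$, then
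\begin{equation}
\label{eq:chi}
nu_0=\chi_\nu(n)\,n^-u_\nu .
\end{equation}
On a cycle $M$ of weight $\nu$ we write $\chi$ for $\chi_\nu$. It vanishes exactly outside $S_\nu$. Its divisor is therefore $\partial M=\sum_i\partial_iM$, where $\partial_iM$ is a combination of MV-cycles of weight $\nu-\alpha_i$.

We say that $f\in\palg$ satisfies the {\em Jacobian identity} on $M$ if, for some constant $c\ne0$,
\begin{equation}
\label{eq:jac}
f(n)\in c\,\chi(n)\,t^{-d}+t^{-d+1}\OO\qquad\text{for all }n\in\wM .
\end{equation}

\subsection{Convolution}

Consider points $s_1,\dots,s_k\in\CC$ together with a rational map $n(t)$ to $\un$ that is regular away from them and has $n(\infty)=1$. When the $s_j$ are distinct, expanding in each $t-s_j$ identifies such maps with $T_0^k$. Given MV-cycles $M_1,\dots,M_k$, take the closure of the locus where the $s_j$ are distinct and $n\in M_1\times\dots\times M_k$. We use translations to set $s_1=0$, and call the resulting irreducible variety $\YY(M_1,\dots,M_k)$. It is the Beilinson-Drinfeld family of these cycles, and it has two standard properties.

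\begin{itemize}
\item[(Y1)] For $g\in\palg$, the expression $g(n(t))\prod_j(t-s_j)^{\deg_{M_j}g}$ is a polynomial in $t$ whose coefficients are regular on the family. Taking $g\in V_i$, we see that when several points collide, the class of $n$ there lies in the closure of the orbit $S$ indexed by the sum of their weights. So no fiber has dimension larger than $\sum\dim M_j$.
\item[(Y2)] Where the points fall into disjoint groups, the family is the product of the (translated) families of the groups.
\end{itemize}

Let $y_j$ be the function $\chi$ of the $j$th factor. It is a rational function on the family.

On $\YY(M,K)$ write $s=s_2$, and call a divisor {\em vertical} if it lies over $s=0$. By (Y1), the vertical prime divisors are MV-cycles of weight $\nu+\kappa$. Writing $\dv_0$ for the vertical part of the divisor of a function, the convolution product is
\[
M*K=\dv_0 s .
\]

\begin{lemma}
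\label{lem:fact}
A nonzero multiple of $s^{(\nu,\kappa)}y_1y_2$ is regular on $\YY(M,K)$ and restricts to $\chi_{\nu+\kappa}$ over $s=0$.
\end{lemma}

\begin{proof}
Let subscripts $0,s,\infty$ denote expansions at these points. The series $n_\infty$ acts on the completion of $\VV$. The number $\chi_{\nu+\kappa}(n_\infty)$ is a polynomial in finitely many of its coefficients, so it is regular on the family.

Now $\VV$ is a lattice vertex algebra~\cite{FB}. For $s\ne0$ put $\Psi(a\otimes b)=Y(b,s)a$. For $\xi=\log n$, the Jacobi identity of $\VV$ reads $\xi_\infty\Psi(a\otimes b)=\Psi(\xi_0a\otimes b+a\otimes\xi_sb)$. Exponentiating gives $n_\infty u_0=\Psi(n_0u_0\otimes n_su_0)$. By (\ref{eq:chi}), the component of weight $\nu+\kappa$ of this vector is $y_1y_2Y(u_\kappa,s)u_\nu$. The coefficient of $u_{\nu+\kappa}$ in $Y(u_\kappa,s)u_\nu$ is a nonzero multiple of $s^{(\nu,\kappa)}$.
\end{proof}

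\subsection{MV-polynomials}

Our convention differs from that of~\cite{BKK} by $\sigma$.

\begin{theorem}[\cite{BKK}]
\label{thm:BKK}
There is a weight-preserving linear isomorphism $M\mapsto\poly_M$ from the span of the MV-cycles to $\palg$ with
\[
\poly_{\rm point}=1,\qquad L_i\poly_M=\poly_{\partial_iM},\qquad \poly_M\poly_K=\poly_{M*K}.
\]
The MV-polynomials $\poly_M$ form a biperfect basis.
\end{theorem}

We use biperfectness through two standard consequences.
\begin{itemize}
\item[(B1)] The minor $\Delta_{w,\lambda}$ spans the weight $\lambda-w\lambda$ part of $\bigcap_i\ker R_i^{\lambda_i+1}$, where $\lambda=\sum\lambda_i\varpi_i$, and it is a multiple of an MV-polynomial.
\item[(B2)] For any reduced word for $w_0$, the lexicographically leading coefficient of the polynomial $\poly_M(x_{i_1}(a_1)x_{i_2}(a_2)\cdots)$ is $1$.
\end{itemize}

We call $M$ {\em real} if $M*M$ is an MV-cycle. By (B2), it is enough that $\poly_M^2$ be a multiple of an MV-polynomial. For example, the cycles of minors are real, since $\Delta_{w,\lambda}^2$ is a multiple of $\Delta_{w,2\lambda}$.

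\section{The Poisson bracket of MV-cycles}
\label{sec:bracket}

\subsection{The bracket on $\palg$}

Regard $\un$ as the open cell of $\gp/\bor^-$. An element $\xi\in\fg$ acts on functions by $\xi f(x)=\frac{d}{da}f(e^{a\xi}x)|_{a=0}$. This action reverses commutators, and $e_{\alpha_i}$ acts as $L_i$. Put
\[
\la f,g\ra=-\sum_{\alpha>0}(e_{-\alpha}f)(e_\alpha g).
\]
The skew-symmetric part $\{f,g\}$ of this operation is the standard Poisson bracket. The formulas are simpler if we keep the symmetric part as well.

\begin{lemma}
\label{lem:rules}
Let $f$ and $g$ have weights $\nu$ and $\kappa$. Then
\begin{itemize}
\item[(a)] $\la f,g\ra+\la g,f\ra=(\nu,\kappa)fg$,
\item[(b)] $L_i\la f,g\ra=\la L_if,g\ra+\la f,L_ig\ra+(\alpha_i,\nu)\,f\,L_ig$,
\item[(c)] $R_i\la f,g\ra=\la R_if,g\ra+\la f,R_ig\ra+(\alpha_i,\kappa)\,g\,R_if$,
\item[(d)] $\sigma\la f,g\ra=\la\sigma g,\sigma f\ra$.
\end{itemize}
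Moreover, $\la\ ,\ \ra$ is the only weight-preserving bilinear operation that satisfies {\rm(b)} and $\la1,1\ra=0$.
\end{lemma}

\begin{proof}
The cotangent space of $\gp/\bor^-$ at $n$ is the isotropic subspace $\Ad_n\fn^-$ of $\fg$, which gives (a). The canonical element of $(\fg/\mathfrak b)\otimes\fn$ is invariant under $\fn$, so ${\rm ad}\,e_{\alpha_i}$ sends $\sum e_{-\alpha}\otimes e_\alpha$ to $\alpha_i\otimes e_{\alpha_i}$. This gives (b). Uniqueness follows by induction on $\nu+\kappa$.

Let $D(f,g)$ be the difference of the two sides of (c). Since $L_j$ commutes with $R_i$, rule (b) gives $L_jD(f,g)=D(L_jf,g)+D(f,L_jg)$. As $D$ vanishes when either argument is constant, it vanishes by induction. Finally, (c) says that $(f,g)\mapsto\sigma\la\sigma g,\sigma f\ra$ satisfies (b), so (d) follows from uniqueness.
\end{proof}

\subsection{The bracket on cycles}

Using the family $\YY(M,K)$, define
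\[
[M,K]=-\dv_0y_2 .
\]

\begin{theorem}
\label{thm:poisson}
For all MV-cycles $M$ and $K$ we have $\la\poly_M,\poly_K\ra=\poly_{[M,K]}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:BKK} and the uniqueness in Lemma~\ref{lem:rules}, it is enough to show that
\begin{equation}
\label{eq:leibniz}
\partial[M,K]=[\partial M,K]+[M,\partial K]+\sum_i(\alpha_i,\nu)\,M*\partial_iK .
\end{equation}
Let $\chi$ be the regular function of Lemma~\ref{lem:fact}. For a prime divisor $D$ of the normalization of $\YY(M,K)$, with valuation $v$, the tame symbol $\pm\chi^{v(y_2)}y_2^{-v(\chi)}$ is a nonzero rational function on $D$. The divisors of all these symbols add up to zero (see~\cite{Ro}). We push this relation forward to $\YY(M,K)$ and keep the part over $s=0$. Three kinds of $D$ contribute.

If $D$ is vertical, then $v(\chi)=0$ and the symbol is $\chi^{v(y_2)}$. These divisors contribute $-\partial[M,K]$.

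If $D$ lies over $\YY(M',K)$ for a component $M'$ of $\partial M$, the symbol is $y_2^{-v(y_1)}$. These contribute $[\partial M,K]$.

If $D$ lies over $\YY(M,K')$ for a component $K'$ of $\partial_iK$, the symbol is a multiple of $(s^{(\nu,\kappa)}y_1)^{v(y_2)}$. Lemma~\ref{lem:fact} for $\YY(M,K')$ shows that on this family
\[
\dv_0(s^{(\nu,\kappa)}y_1)=[M,K']+(\alpha_i,\nu)M*K'.
\]
So these divisors contribute the remaining terms of (\ref{eq:leibniz}).
\end{proof}

\subsection{Example}
\label{sec:example}

Take $\mathsf{SL}_3$, with matrix entries $x_{ij}$, and put $p=x_{12}x_{23}-x_{13}$. Let $M$ and $K$ be the cycles of $x_{12}$ and $x_{23}$, as in \cite[Section~3.3]{AK}. The family consists of the matrices with
\[
x_{12}=\frac{y_1}{t},\qquad x_{23}=\frac{y_2}{t-s},\qquad x_{13}=\frac zt,\qquad y_1y_2=-sz .
\]
Over $s=0$, the component $y_1=0$ is the cycle of $x_{13}$, and the component $y_2=0$ is the cycle of $p$. The divisor of $s$ gives $x_{12}x_{23}=x_{13}+p$, and the divisor of $y_2$ gives $\la x_{12},x_{23}\ra=-p$.

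\section{Periodic polynomials}
\label{sec:periodic}

\subsection{Flows}

Let $f\neq0$ have weight $\nu$. On $\un_f=\{f\ne0\}$ consider the vector field
\[
H_f=\la f,\,\cdot\,\ra/f .
\]
It is the sum of the Hamiltonian field of $\log f$ and the element $\nu/2$ of $\ft$. Hence it commutes with $\tor$ and preserves $\la\ ,\ \ra$. By Lemma~\ref{lem:rules}(a), $f$ is an eigenvector of $H_f$ with eigenvalue $d$.

We call $f$ {\em periodic} if $\CC[\un_f]=\bigoplus_{k\in\ZZ}A_k$, where $H_f$ acts on $A_k$ by $k$. Equivalently, $H_f$ integrates to an algebraic action $\phi_z$ of $\CC^*$ on $\un_f$. We then write $\deg_fg$ and $\low_fg$ for the largest and smallest $k$ such that $g$ has a nonzero component in $A_k$.

Let $\un^\circ$ be the set where no $p_i$ vanishes. There we can write $nw_0=bn'$ uniquely, with $b\in\bor^-$ and $n'\in\un$. For tangent vectors $\delta,\delta'$ to $\un^\circ$ put
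\[
\beta(\delta,\delta')=(\delta n\,n^{-1},\ \delta'b\,b^{-1}).
\]

\begin{lemma}
\label{lem:beta}
Let $f\ne0$ have weight $\nu$. Then
\begin{itemize}
\item[(a)] $\beta(\delta,H_f)=\delta\log f$, so that $\beta$ is inverse to the bracket on $\un^\circ$;
\item[(b)] $H_fp_i=(\varpi_i,\nu)\,p_i$;
\item[(c)] the divergence of $H_f$ for the invariant volume form of $\un$ is $|\nu|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X\in\Ad_n\fn^-$ be the differential of $\log f$ at $n$, and let $X_-+X_0+X_+$ be its triangular decomposition. Then $X_0=\nu$, and the vector $\delta'=H_f$ has $\delta'n\,n^{-1}=-X_+=(X_-+X_0)-X$. Differentiating $nw_0=bn'$ shows that $\delta'b\,b^{-1}$ is the first component of $\delta'n\,n^{-1}$ in $\fg=\mathfrak b^-\oplus\Ad_n\fn^-$. So $\delta'b\,b^{-1}=X_-+X_0$. Pairing with $\delta n\,n^{-1}\in\fn$ gives (a), and $p_i=\varpi_i(b)$ gives (b).

The fields $e_\alpha$ with $\alpha>0$ preserve volume, so the divergence is $-\sum_{\alpha>0}e_\alpha e_{-\alpha}\log f$. The Casimir element kills functions on $\gp/\bor^-$, and $\ft$ sends $\log f$ to constants. Hence $\sum(e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha)\log f=0$. Since $(e_\alpha e_{-\alpha}-e_{-\alpha}e_\alpha)\log f=-(\alpha,\nu)$, we get (c).
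\end{proof}

\begin{lemma}
\label{lem:right}
If $f$ is periodic, then $\deg_fR_ig\le\deg_fg$ for all $g$, and $\deg_fR_if<d$.
\end{lemma}

\begin{proof}
The derivation $R_i$ of the finitely generated algebra $\bigoplus A_k$ is a finite sum of homogeneous derivations. Let $R\neq 0$ be the one of highest degree $k$. It satisfies Lemma~\ref{lem:rules}(c), because the grading respects the bracket and the weights.

Suppose $Rf=0$. Then that rule says that $R$ commutes with $H_f$. So $k=0$, and both claims hold.

Suppose $Rf\neq0$. A power of $R_i$ kills $f$, hence so does a power of $R$. Let $f_0=R^ef$ be the last nonzero iterate. It lies in $A_{d+ke}$ and has weight $\nu_0=\nu-e\alpha_i$. Apply $R^e$ to $\la f,f_0\ra=(d+ke)ff_0$. Since $Rf_0=0$, we get
\[
(d+ke)f_0^2=\la f_0,f_0\ra+e(\alpha_i,\nu_0)f_0^2=\bigl(d-\tfrac12e^2(\alpha_i,\alpha_i)\bigr)f_0^2 .
\]
So $k<0$, and again both claims hold.
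\end{proof}

\subsection{The cycle swept out by a flow}

Let $f$ be periodic. For an arc $u\in\un_f(\OO)$, define the loop
\[
\gamma_u(t)=\phi_{1/t}(u(t)).
\]
Thus $g(\gamma_u)=t^{-k}g(u)$ for $g\in A_k$. When $u$ is constant, $\gamma_u$ is an orbit of the flow.

For instance, let $f=x_{12}$ in Section~\ref{sec:example}. Then $\phi_z$ multiplies $x_{12}$ and $x_{13}$ by $z$ and fixes $p$. The $\gamma_u$ are the loops in $x_1(\CC^*t^{-1})\un(\OO)$.

\begin{prop}
\label{prop:sweep}
Let $f$ be periodic of weight $\nu$. There is an MV-cycle $M=M_f$ of weight $\nu$ such that
\begin{itemize}
\item[(a)] $\deg_Mg=\deg_fg$ for all $g\in\palg$;
\item[(b)] $f$ satisfies the Jacobian identity on $M$;
\item[(c)] $u\mapsto\gamma_u$ is a bijection from $\un_f(\OO)$ onto $\{n\in\wM\mid\chi(n)\ne0\}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $C$ be the set of loops $n$ such that
\begin{equation}
\label{eq:poles}
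g(n)\in t^{-\deg_fg}\OO\quad\text{for all }g\in\palg
\end{equation}
and $f(n)$ has a pole of order exactly $d$. For such $n$, condition (\ref{eq:poles}) extends to $g\in\CC[\un_f]$. So the formula $g(u)=t^kg(n)$ for $g\in A_k$ defines an arc $u$, and $u\mapsto\gamma_u$ is a bijection onto $C$.

By Lemma~\ref{lem:right}, $C$ is stable under right multiplication by $\un(\OO)$. The same lemma and Lemma~\ref{lem:beta}(b) give $\deg_f\le(\varpi_i,\nu)$ on $V_i$. So the image of $C$ in $T_0$ lies in $\overline{S_\nu}$. Let $M$ be its closure.

The map from arcs to $M$ factors through a variety of jets of $\un_f$, which is smooth and irreducible. In left-invariant frames, its differential is an $\OO$-linear map $\fn(\OO)\to\fn(\KK)$ followed by the projection to $\fn(\KK)/\fn(\OO)$. By Lemma~\ref{lem:beta}(c), the first map has determinant $t^{-|\nu|}$. Hence the differential has rank at least $|\nu|$. Therefore $M$ is an MV-cycle of weight $\nu$, and $C$ is dense in $\wM$. It follows that (\ref{eq:poles}) holds on $\wM$. The bound is attained for generic $u$, which proves (a).

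The coefficient of $t^{-d}$ in $f(\gamma_u)$ is $f(u(0))$. So (b) and (c) will follow once we show that $\chi(\gamma_u)/f(u(0))$ is a nonzero constant. We may assume that $u(0)\in\un^\circ$.

Put $n=\gamma_u$. Each $p_i(n)$ has a pole of order exactly $(\varpi_i,\nu)$. So in $nw_0=bn'$ we have $b=n^-t^{-\nu}h$, with $n^-\in\un^-(\KK)$ and $h\in\tor(\OO)$. Also $n'\in\un(\OO)$, because $v_i^*(n'v)=v_i^*(nw_0v)/p_i(n)$ has no pole. Thus (\ref{eq:chi}) holds and $\chi(n)\neq0$.

Let $\delta$ be a variation of $u$. Put $\xi=\delta n\,n^{-1}$ and $\eta=h^{-1}\delta h\in\ft(\OO)$, and denote $d/dt$ by a dot. Differentiating (\ref{eq:chi}) shows that $\delta\log\chi$ is the coefficient of $u_\nu$ in $(n^-)^{-1}\xi n^-u_\nu$. On $\VV$ we have
\[
(n^-)^{-1}\xi\,n^-=\Ad_{n^-}^{-1}\xi-\Res\,\bigl(\xi,\dot n^-(n^-)^{-1}\bigr)\,dt ,
\]
and the Cartan component of $\Ad_{n^-}^{-1}\xi$ is $\eta$. Since $\dot bb^{-1}=\dot n^-(n^-)^{-1}+\Ad_{n^-}(\dot hh^{-1}-\nu/t)$, this gives
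\[
\delta\log\chi=(\nu,\eta(0))-\Res\,\bigl(\xi,\dot n^-(n^-)^{-1}\bigr)\,dt=-\Res\,\beta(\delta n,\dot n)\,dt .
\]
The vectors $\delta n$ and $\dot n$ are the images of $\delta u$ and $\dot u-H_f/t$ under $\phi_{1/t}$. The flow preserves the bracket, hence also $\beta$. By Lemma~\ref{lem:beta}(a),
\[
\beta(\delta n,\dot n)=\beta(\delta u,\dot u)-t^{-1}\delta\log f(u).
\]
The first term on the right has no pole. So $\delta\log\chi=\delta\log f(u(0))$, as required.
\end{proof}

\subsection{Reciprocity}

\begin{lemma}
\label{lem:recip}
Let $f$ and $g$ be periodic, of weights $\nu$ and $\kappa$.
\begin{itemize}
\item[(a)] $\deg_fg+\low_gf=(\nu,\kappa)$.
\item[(b)] If $M_f=M_g$, then $f$ and $g$ are proportional.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\deg_f$ to rational functions, and let $\bar g$ be the top component of $g$. The operator $H_g$ does not raise $\deg_f$, and on top components it acts as $H_{\bar g}$. By Lemma~\ref{lem:rules}(a), $H_{\bar g}f=cf$ with $c=(\nu,\kappa)-\deg_fg$. So if $Q$ is a polynomial with $Q(H_g)f=0$, then $Q(c)=0$. Hence $c$ is one of the eigenvalues of $H_g$ occurring in $f$, and $c\geq\low_gf$.

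Now exchange $f$ and $g$, and use bottom components. The same argument shows that $(\nu,\kappa)-\low_gf$ is an eigenvalue of $H_f$ occurring in $g$, so it is at most $\deg_fg$. This proves (a).

If $M_f=M_g$, then $\kappa=\nu$ and $\deg_f=\deg_g$ on $\palg$. So $\deg_fg=d$, and $\low_fg=2d-\deg_gf=d$. Thus $g\in A_d$, and the coefficient of $t^{-d}$ in $g(\gamma_u)$ is $g(u(0))$. By the Jacobian identities for $f$ and $g$, this is a constant multiple of $f(u(0))$.
\end{proof}

\section{Real MV-cycles}
\label{sec:real}

\subsection{From cycles back to flows}

On $\YY(M,M)$ consider the functions $Y_1=(-s)^dy_1$ and $Y_2=s^dy_2$. Call $M$ {\em balanced} if, along every vertical divisor of the normalization, $Y_1$ and $Y_2$ are units and $(Y_2-Y_1)/s$ has no pole. By Lemma~\ref{lem:fact}, the product $Y_1Y_2$ is always a unit there.

\begin{lemma}
\label{lem:balanced}
\begin{itemize}
\item[(a)] A real cycle is balanced.
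\item[(b)] Suppose some $f$ satisfies the Jacobian identity on $M$. Then $M$ is balanced, and $s^{\deg_Kf}y_2$ is regular on $\YY(K,M)$ for every $K$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) There is just one vertical divisor, and its local ring is a discrete valuation ring with uniformizer $s$. The involution $(s,n(t))\mapsto(-s,n(t+s))$ fixes this divisor pointwise and exchanges $Y_1$ with $Y_2$. So the two functions have the same order, which must be zero, and the same restriction to the divisor.

(b) Put $a=\deg_Kf$. By (Y1), the polynomial $F(t)=t^a(t-s)^df(n(t))$ has regular coefficients on $\YY(K,M)$. By (\ref{eq:jac}), $F(s)=cs^ay_2$. If $K=M$, then $a=d$, $F(0)=cY_1$ and $F(s)=cY_2$. So $Y_1$, $Y_2$ and $(Y_2-Y_1)/s$ are all regular.
\end{proof}

For a balanced cycle we are not given a polynomial $f$. But we can build a substitute for $F(t)$ by interpolation, using many copies of $M$.

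\begin{prop}
\label{prop:interp}
If $M$ is balanced, then $\poly_M$ is periodic. If moreover $s^ay_2$ has no vertical pole on the normalization of $\YY(K,M)$, where $a\in\ZZ$, then
\[
\low_{\poly_M}\poly_K\geq(\nu,\kappa)-a .
\]
\end{prop}

\begin{proof}
Fix $K$ and such an integer $a$. Choose $b$ so that $s^b/y_2$ has no vertical pole either. Then $a+b\ge0$. Choose $\ell>a+b$.

Let $\YY$ be the family with $K$ at the point $0$ and copies of $M$ at points that we now call $s_0,\dots,s_\ell$, with functions $y_0,\dots,y_\ell$. Remove from $\YY$ the subfamilies in which one copy of $M$ is replaced by a component of $\partial M$. Let $X$ be the normalization of what remains. Put
\[
G_j=s_j^a\,y_j\prod_{k\ne j}(s_j-s_k)^d .
\]
Let $G(t)$ and $G'(t)$ be the polynomials of degree at most $\ell$ with $G(s_j)=G_j$ and $G'(s_j)=s_j^{a+b}/G_j$ for all $j$.

We claim that their coefficients are regular on $X$. This is clear where the points $0,s_0,\dots,s_\ell$ are distinct. Since $X$ is normal, it remains to check the prime divisors in the complement. By the bound on fibers in (Y1), each of these dominates a hyperplane $s_j=0$ or $s_j=s_k$. By (Y2), it comes from a vertical divisor for $\YY(K,M)$ or $\YY(M,M)$, and the $G_i$ of the uninvolved points are units along it.

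Over $s_j=0$, both $G_j$ and $s_j^{a+b}/G_j$ are regular by the choice of $a$ and $b$. Over $s_j=s_k$, we have $G_j=Y_1W(s_j)$ and $G_k=Y_2W(s_k)$, where $W(t)=t^a\prod_{i\ne j,k}(t-s_i)^d$. Since $M$ is balanced, these are units that agree modulo $s_j-s_k$. In both cases Newton's interpolation formula has no poles, and the claim follows.

By construction, $GG'\equiv t^{a+b}$ modulo $\prod_j(t-s_j)$. Let $X_0\subset X$ be the reduced locus $s_1=\dots=s_\ell=0$, and write $s=s_0$. On $X_0$ we have
\[
GG'\equiv t^{a+b}\pmod{t^\ell}.
\]
So at each point of $X_0$, the orders of $G$ and $G'$ at $t=0$ add up to $a+b$. Both orders are upper semicontinuous, hence locally constant. On an irreducible subvariety of $X_0$ we can thus write $G=t^eU(t)$, where $0\le e\le a+b$ and $U(0)$ is invertible. Evaluating at $t=s$, we find that
\begin{equation}
\label{eq:unit}
s^{a+\ell d-e}\,y_0=U(s)\quad\text{is a unit near } s=0 .
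\end{equation}

Let $K'$ be a cycle occurring in $K*M*\dots*M$, with $\ell$ copies of $M$. Sending $s_1,\dots,s_\ell$ to zero one at a time and using (Y2), we see that $\YY(K',M)\subset\YY$. None of its vertical divisors was removed entirely, since the removed families have smaller fibers. Apply (\ref{eq:unit}) to an irreducible subvariety of $X_0$ that maps finitely onto the remaining part of $\YY(K',M)$. We obtain
\[
[K',M]=(a+\ell d-e)\,K'*M .
\]
The cycle $K'$ has weight $\kappa+\ell\nu$. By Theorem~\ref{thm:poisson} and Lemma~\ref{lem:rules}(a), the function $\poly_{K'}/\poly_M^\ell$ is therefore an eigenvector of $H_{\poly_M}$ with eigenvalue
\begin{equation}
\label{eq:eigen}
(\nu,\kappa)-a+e .
\end{equation}
The polynomial $\poly_K$ is a linear combination of these functions. Since $K$ was arbitrary, both assertions follow.
\end{proof}

\subsection{The main theorem}

\begin{theorem}
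\label{thm:main}
Every periodic polynomial $f$ is a multiple of the MV-polynomial of $M_f$. For an MV-cycle $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is real;
\item $\poly_M$ is periodic;
\item $M=M_f$ for some periodic $f$;
\item $\poly_M$ satisfies the Jacobian identity on $M$;
\item some polynomial satisfies the Jacobian identity on $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
We work with polynomials up to scalars. For periodic $f$, put $f^\vee=\poly_{M_f}$. By Proposition~\ref{prop:sweep}(b), Lemma~\ref{lem:balanced}(b) and Proposition~\ref{prop:interp}, $f^\vee$ is again periodic. By Lemma~\ref{lem:recip}(b), there are finitely many periodic polynomials of each weight, and $f\mapsto f^\vee$ permutes them.

Let $f$ and $g$ be periodic, of weights $\nu$ and $\kappa$. Apply Proposition~\ref{prop:interp} to the balanced cycle $M_g$, with $M_f$ in the role of $K$ and $a=\deg_fg$. It gives $\low_{g^\vee}f^\vee\ge(\nu,\kappa)-\deg_fg$. By reciprocity this says that $\deg_{f^\vee}g^\vee\le\deg_fg$. Some power of our permutation fixes both $f$ and $g$, so in fact
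\begin{equation}
\label{eq:equal}
\deg_{f^\vee}g^\vee=\deg_fg .
\end{equation}

Next we show that the minors are fixed. Their cycles are real, so they are periodic by Lemma~\ref{lem:balanced}(a) and Proposition~\ref{prop:interp}. Among them is the only polynomial $z_i$ of weight $\alpha_i$, and necessarily $z_i^\vee=z_i$. The loops of its cycle form the set $x_i(\CC t^{-1})\un(\OO)$. Hence $\deg_{z_i}g$ is the largest $k$ with $L_i^kg\ne0$. For periodic $g$ of weight $\kappa$, parts (a) and (d) of Lemma~\ref{lem:rules} and reciprocity now give
\[
\max\{k\mid R_i^kg\ne0\}=\deg_{z_i}\sigma g=(\alpha_i,\kappa)-\low_{z_i}g=\deg_gz_i .
\]
By (\ref{eq:equal}), this number is the same for $g$ and $g^\vee$. So (B1) shows that $\Delta^\vee=\Delta$ for every minor $\Delta$.

Using (\ref{eq:equal}) again, $\deg_{f^\vee}\Delta=\deg_f\Delta$ for all minors. By Proposition~\ref{prop:sweep}(a) and Section~\ref{sec:loops}, $M_{f^\vee}=M_f$. So $f^\vee=f$ by Lemma~\ref{lem:recip}(b). This is the first assertion.

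Each of (1) and (5) makes $M$ balanced, and so implies (2). Assume (2), and put $f=\poly_M$. The first assertion gives $M_f=M$, hence (3) and (4). Either of these implies (5). Finally, $f^2$ is periodic because $H_{f^2}=2H_f$. So it is a multiple of an MV-polynomial, and (1) holds.
\end{proof}

\begin{cor}
\label{cor:smooth}
If $M$ is real, then $M\cap S_\nu$ is smooth and is homotopy equivalent to $\{n\in\un\mid\poly_M(n)\ne0\}$.
\end{cor}

\begin{proof}
For $f=\poly_M$, Proposition~\ref{prop:sweep}(c) gives $\un_f(\OO)\cong(M\cap S_\nu)\times\un(\OO)$. The formulas in its proof show that this map and its inverse are algebraic. So $M\cap S_\nu$ is a retract of a smooth variety of jets, and is itself smooth. Moreover $\un(\OO)$ is contractible, and arcs contract to their initial points.
\end{proof}

\begin{remarks}

$\bullet$ For real cycles this gives the kind of definition sought in \cite[Section~5.4]{AK}. Up to the scalar fixed by (B2), $\poly_M$ is the unique periodic polynomial whose flow sweeps out $M$.

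$\bullet$ Anderson and Kogan observed that their identity fails for the Kostant picture $\pp_!$, which comes from Leclerc's imaginary vector~\cite{Le}. By Theorem~\ref{thm:main}, no other polynomial can repair the identity on this cycle.

$\bullet$ Corollary~\ref{cor:smooth} should be compared with the theorem of Lapid and M\'\i nguez~\cite{LM}, which characterizes square-irreducible representations with regular multisegments by a smoothness condition on Schubert varieties. We do not know whether the converse of the corollary holds. Nor do we know whether every real MV-polynomial is a cluster monomial.
\end{remarks}

\subsection{The Anderson-Kogan conjecture}

Here we work in type~A and use the notation of~\cite{AK}. The MV-polynomials defined there agree with ours. Indeed, both constructions respect products, and the rule $L_i\poly_M=\poly_{\partial_iM}$ shows by induction that the projective space attached to the single root $\alpha_{ij}$ has polynomial $x_{ij}$.

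Let $\pp$ be a Kostant picture, and let its cycle have highest and lowest coweights $\lambda$ and $\mu$. Let $Y=\nn\cdot\underline\mu$ be a lattice in the cycle, with $\nn\in\un(\CC[t,t^{-1}])$. Put $d'=\frac12((\mu,\mu)-(\lambda,\lambda))$; this is the integer called $d$ in~\cite{AK}. Then $\chi_1(Y)$ is the coefficient of $t^{d'}$ in $\poly_\pp(\nn)$. The number $\chi_2(Y)$ is the Jacobian of $\pi_\lambda\pi_\mu^{-1}$, where $\pi_\lambda,\pi_\mu$ are the projections of $Y$ to $\underline\lambda,\underline\mu$. It is computed in the bases indexed by the left and right ends of the roots in $\pp$.

\begin{theorem}
\label{thm:AK}
Suppose that $\poly_\pp$ is a cluster monomial, or more generally that its cycle is real. Then $\poly_\pp(\nn)$ has no terms of degree less than $d'$, the number $\chi_1(Y)$ does not depend on the choice of $\nn$, and $\chi_1=\chi_2$. Conversely, these properties imply that the cycle is real.
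\end{theorem}

\begin{proof}
Cluster monomials are periodic by Proposition~\ref{prop:cluster}. Put $\nu=\lambda-\mu$ and $n=t^\mu\nn t^{-\mu}\in\wM$. Then $\poly_\pp(\nn)=t^{-(\mu,\nu)}\poly_\pp(n)$ and $d'=-(\mu,\nu)-d$. The Jacobian $\chi_2$ is the ratio of the Pl\"ucker coordinates of $Y$ at $\underline\lambda$ and $\underline\mu$, so it is a multiple of $\chi$. Since Laurent polynomial loops are dense in $\wM$, Theorem~\ref{thm:main} gives everything except the value of the constant in $\chi_1=c\chi_2$. We compute it on one family of lattices.

Let $m_{ij}$ be the multiplicity of $\alpha_{ij}$ in $\pp$. For parameters $a_{ij}$ define
\[
v_{ii}=e_i,\qquad v_{ij}=t^{-m_{ij}}(v_{i+1,j}+a_{ij}v_{i,j-1}),\qquad w_{ij}=a_{i,i+1}a_{i,i+2}\cdots a_{ij}.
\]
Let $Y$ be spanned by the standard lattice and the vectors $t^kv_{ij}$ with $0\le k<m_{ij}$. By \cite[Section~2.5]{AK}, $Y$ lies in the cycle of $(\pp,0)$. The vector $t^kv_{ij}$ involves only the columns $i$ through $j$. It has a single term in column $j$, with coefficient $1$, and a single term in column $i$, with coefficient $w_{ij}$. These terms sit at the two ends of the corresponding root. So both projections are triangular, and
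\[
\chi_2(Y)=w^\pp:=\prod w_{ij}^{m_{ij}}.
\]

We have $Y=\nn\cdot\underline\mu$, where $\nn$ has columns $t^{\mu_j}v_{1j}$. At $t=1$, the matrix $\nn$ is the product of the factors $x_{j-1}(a_{ij})$, ordered by decreasing $i$ and then by increasing $j$. This is a reduced word for $w_0$. For general $t$, each $a_{ij}$ is simply multiplied by a power of $t$. Hence $c$ is the coefficient of $w^\pp$ in $\poly_\pp(\nn)$ at $t=1$.

Order the monomials lexicographically, following the order of the factors. The leading monomial of $x_{ij}(\nn)$ is $w_{ij}$. By \cite[Section~4.2]{AK}, $\poly_\pp$ is a nonzero multiple of $x^\pp$ plus terms $x^\qq$, with $\qq$ obtained from $\pp$ by fusions. A fusion replaces $x_{ij}x_{i'j'}$ by $x_{ij'}x_{i'j}$, where $i<i'\le j<j'$. In the leading monomial it replaces $a_{i'k}$ by $a_{ik}$ for $j<k\le j'$, which lowers it. So $w^\pp$ is the leading monomial of $\poly_\pp(\nn)$, and $c=1$ by (B2).
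\end{proof}

\subsection{Other types}
\label{sec:other}

Now let $\gp$ be any simply connected simple group, and let $m\in\{1,2,3\}$ be the ratio of the squared lengths of its long and short roots. Loops still lie in $\un$, but MV-polynomials are functions on the group $\un^\vee$ of the Langlands dual. On both $\palg$ and $\CC[\un^\vee]$, define the bracket by the form in which short roots have squared length $2$. Call $f$ {\em strictly periodic} if it is periodic and all eigenvalues of $H_f$ are divisible by $m$.

The arguments before Theorem~\ref{thm:main} did not use an identification of $\un$ with $\un^\vee$. They apply with the form on $\fg$ in which long roots have squared length $2$, as follows.

The weights of cycles lie in the coroot lattice. Lemma~\ref{lem:fact} holds because the vectors $u_\nu$ generate a lattice vertex subalgebra of $\VV$. In Theorem~\ref{thm:BKK}, $\partial_i$ corresponds to a positive multiple of $L_i$, which does not affect Lemma~\ref{lem:rules}(b). So Theorem~\ref{thm:poisson} and Proposition~\ref{prop:interp} hold for the bracket on $\CC[\un^\vee]$. Lemma~\ref{lem:recip}(a) holds for any normalization. The rest of Section~\ref{sec:periodic} applies to $\frac1m\la\ ,\ \ra$ on $\palg$. It attaches a cycle $M_f$ to each strictly periodic $f$, with $\deg_{M_f}=\frac1m\deg_f$.

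\begin{theorem}
\label{thm:all}
In every type, the periodic polynomials are exactly the nonzero multiples of the polynomials of real MV-cycles. An MV-cycle $M$ for $\gp$ is real if and only if $M=M_f$ for a strictly periodic $f\in\palg$, and if and only if some $f\in\palg$ satisfies the Jacobian identity on $M$.
\end{theorem}

\begin{proof}
For strictly periodic $f$ put $f^\vee=\poly_{M_f}\in\CC[\un^\vee]$. As before, $f^\vee$ is periodic and determines $f$ up to a scalar, and $\deg_{f^\vee}g^\vee\le\frac1m\deg_fg$.

Let $h$ be periodic, so that $f=h^m$ is strictly periodic. We claim that $f^\vee$ is strictly periodic too. In the proof of Proposition~\ref{prop:interp}, take $M=M_f$ and $a=\deg_Kf$. Modulo $\prod(t-s_j)$, the polynomial $G$ is then a constant multiple of $t^a\prod(t-s_j)^df(n(t))$, which is an $m$th power. As $e<\ell$, the order $e$ is divisible by $m$. So are $a$ and $(\nu,\kappa)$, the latter because $\nu$ is $m$ times the weight of $h$. The claim follows from (\ref{eq:eigen}).

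We can therefore define $\theta h=((h^m)^\vee)^\vee\in\palg$, using the dual group for the second step. This map preserves weights, is injective up to scalars, and satisfies $\deg_{\theta g}\theta h\le\deg_gh$. The proof of Theorem~\ref{thm:main} applies to it, with $M_{h^m}$ as the cycle of $h$. The only change is that $\deg_{z_i}g$ is now a fixed positive multiple of the largest $k$ with $L_i^kg\neq0$. We conclude that $\theta h$ is proportional to $h$. Thus $h$ is a multiple of the polynomial of the cycle swept out by $(h^m)^\vee$.

This holds for both $\gp$ and its dual. The equivalences now follow as in Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Cluster monomials}

We use two facts about the cluster structure on $\palg$, which comes from~\cite{BFZ} and is described for type~A in \cite[Appendix~A]{AK}. Let $c_1,\dots,c_r$ be any cluster, including the frozen variables; these are homogeneous polynomials with rational coefficients. First, every element of $\palg$ is a Laurent polynomial in the $c_k$. Second, the cluster structure is compatible with the standard Poisson structure in the sense of~\cite{GSV}: each $\{c_j,c_k\}$ is a constant multiple of $c_jc_k$. For both facts in all types, see~\cite{GY}.

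\begin{prop}
\label{prop:cluster}
Every cluster monomial is periodic.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:rules}(a), $\la c_j,c_k\ra=\lambda_{jk}c_jc_k$ for some constants $\lambda_{jk}$. In a Chevalley basis, the bracket preserves the polynomial ring $\ZZ[\un]$. Rescaling the $c_k$ to be primitive in this ring, we see from Gauss's lemma that $\lambda_{jk}\in\ZZ$.

If $f=\prod c_j^{a_j}$, then $H_f=\sum a_jH_{c_j}$ multiplies each Laurent monomial in the cluster by an integer. The invariant subspace $\CC[\un_f]$ of the Laurent ring is therefore a sum of eigenspaces with integer eigenvalues.
\end{proof}

So a cluster monomial is a multiple of an MV-polynomial. The factor is $1$ by (B2). Indeed, a cluster variable $c$ and its mutation $c'$ have positive integer leading coefficients in the sense of (B2), being subtraction-free and integral. In an exchange relation $cc'=m_1+m_2$, the monomials $m_1$ and $m_2$ are multiples of different MV-polynomials, which have different leading monomials. By induction from the initial minors, all these leading coefficients equal~$1$.

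\begin{thebibliography}{FGMRZ}

\bibitem[AK]{AK} J.~Anderson and M.~Kogan, {\em The algebra of Mirkovi\'c-Vilonen cycles in type A}, arXiv:math/0505100.

\bibitem[BDK]{BDK} R.~Bai, A.~Dranowski and J.~Kamnitzer, {\em Computing fusion products of MV cycles using the Mirkovi\'c-Vybornov isomorphism}, arXiv:2106.07101.

\bibitem[BGL]{BGL} P.~Baumann, S.~Gaussent and P.~Littelmann, {\em Bases of tensor products and geometric Satake correspondence}, arXiv:2009.00042.

\bibitem[BKK]{BKK} P.~Baumann, J.~Kamnitzer and A.~Knutson, {\em The Mirkovi\'c-Vilonen basis and Duistermaat-Heckman measures}, Acta Math. {\bf 227} (2021).

\bibitem[BFZ]{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, {\em Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. {\bf 126} (2005).

\bibitem[BF]{BF} A.~Braverman and M.~Finkelberg, {\em Semi-infinite Schubert varieties and quantum K-theory of flag manifolds}, arXiv:1111.2266.

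\bibitem[Da]{Da} I.~Danilenko, {\em Stable envelopes for slices of the affine Grassmannian}, preprint (2022).

\bibitem[FGMRZ]{FGMRZ} T.~Fell, T.~Goertzen, L.~Maltoni, A.~Romanov and V.~L.~Zhang, {\em The change of basis between dual canonical and Mirkovi\'c-Vilonen bases in type A}, arXiv:2612.34352.

\bibitem[FB]{FB} E.~Frenkel and D.~Ben-Zvi, {\em Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[GSV]{GSV} M.~Gekhtman, M.~Shapiro and A.~Vainshtein, {\em Cluster algebras and Poisson geometry}, arXiv:math/0208033.

\bibitem[GeY]{GeY} M.~Gekhtman and M.~Yakimov, {\em Completeness of determinantal Hamiltonian flows on the matrix affine Poisson space}, arXiv:0809.4650.

\bibitem[GY]{GY} K.~R.~Goodearl and M.~T.~Yakimov, {\em Cluster algebra structures on Poisson nilpotent algebras}, arXiv:1801.01963.

\bibitem[Ka]{Ka} J.~Kamnitzer, {\em Mirkovi\'c-Vilonen cycles and polytopes}, Ann. of Math. {\bf 171} (2010).

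\bibitem[KKKO]{KKKO} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.-j.~Oh, {\em Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem[LM]{LM} E.~Lapid and A.~M\'\i nguez, {\em Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. {\bf 339} (2018).

\bibitem[Le]{Le} B.~Leclerc, {\em Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups {\bf 8} (2003).

\bibitem[LuMi]{LuMi} J.-H.~Lu and Y.~Mi, {\em Generalized Bruhat cells and completeness of Hamiltonian flows of Kogan-Zelevinsky integrable systems}, arXiv:1708.01375.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, {\em Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. {\bf 166} (2007).

\bibitem[Ro]{Ro} M.~Rost, {\em Chow groups with coefficients}, Doc. Math. {\bf 1} (1996).

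\bibitem[SW]{SW} G.~Segal and G.~Wilson, {\em Loop groups and equations of KdV type}, Publ. Math. IH\'ES {\bf 61} (1985).

\end{thebibliography}

\end{document}
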